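# The isoperimetric problem in $\widetilde{\mathrm{SL}}(2,\mathbb R)$, and a counterexample to the uniqueness conjecture of Meeks, Mira, Pérez and Ros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem in Thurston's geometry $\widetilde{\mathrm{SL}}(2,\mathbb R)$: for every metric with a four-dimensional isometry group, the solutions are exactly the balls bounded by rotational constant mean curvature spheres. We then show that this picture fails under every small left invariant perturbation that breaks the rotational symmetry. The perturbed spaces contain arbitrarily large unstable constant mean curvature spheres, and non-congruent isoperimetric domains of equal volume. This disproves a conjecture of Meeks, Mira, Pérez and Ros.

## 1. Introduction

Throughout, *mean curvature* means the sum $\lambda=2H$ of the principal curvatures, and CMC means constant mean curvature. Let $X$ be a homogeneous three-manifold diffeomorphic to $\mathbb R^3$, with Cheeger constant $\mathrm{Ch}(X)$. Meeks, Mira, Pérez and Ros classified its CMC spheres.

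**(F1)** [MMPR2, Theorems 1.1 and 1.2] An immersed sphere $S_\lambda$ of mean curvature $\lambda\ge0$ exists exactly when $\lambda>\mathrm{Ch}(X)$. It is unique up to isometry, has index one, bounds an immersed mean convex ball, and depends analytically on $\lambda$.

We write $A(\lambda)$ for its area and $V(\lambda)$ for the volume of the ball, so that $A'=\lambda V'$. The expectation behind this classification was that these spheres solve the isoperimetric problem.

**Uniqueness of Isoperimetric Domains Conjecture** [MMPR1, §1]. *For each $V>0$, $X$ has a unique isoperimetric domain of volume $V$ up to congruence, and it is topologically a ball.*

It was also conjectured that every $S_\lambda$ is isoperimetric, and that these spheres foliate the complement of a point; see [MP].

**Previous results.** The conjecture is classical in $\mathbb R^3$ and $\mathbb H^3$. It was proved in $\mathbb H^2\times\mathbb R$ by Hsiang and Hsiang [HH], and recently in $\mathrm{Nil}_3$ by Espinar and Mira [EM]. In the standard $\mathrm{Sol}_3$, isoperimetric surfaces are spheres; see [DM]. Pedrosa [P] solved the problem in $\mathbb S^2\times\mathbb R$. These results use reflections or dilations. To my knowledge, $\widetilde{\mathrm{SL}}(2,\mathbb R)$ was the last Thurston geometry in which the topology of the solutions was unknown, and no counterexample to the conjectures was known in any $X$.

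**New results.** Regard $\widetilde{\mathrm{SL}}(2,\mathbb R)$ as the universal cover of the unit tangent bundle of $\mathbb H^2$, with its standard left invariant coframe $\omega^1,\omega^2,\omega^3$. By [Mi], every left invariant metric is homothetic to one of
$$g_{\tau,a}=e^{a}(\omega^1)^2+e^{-a}(\omega^2)^2+4\tau^2(\omega^3)^2,\qquad \tau>0,\ a\in\mathbb R .$$
Call this space $X_{\tau,a}$. The rotationally symmetric ones are $X_{\tau,0}=\mathbb E(-1,\tau)$.

**Theorem A.** *For every $\tau>0$, the isoperimetric domains of $X_{\tau,0}$ are exactly the balls bounded by rotational CMC spheres. There is exactly one of each volume, up to isometry.*

**Theorem B.** *For every $\tau>0$ there is $a_0>0$ such that the following hold in $X=X_{\tau,a}$ whenever $0<|a|<a_0$.*

1. *There are $\lambda_n\searrow \mathrm{Ch}(X)$ with $V'(\lambda_n)>0$. The spheres $S_{\lambda_n}$ are unstable under volume-preserving variations, and hence are not isoperimetric.*
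2. *For some volume, $X$ has two non-congruent isoperimetric domains. Moreover, the conclusion of the conjecture fails for an unbounded set of volumes.*
3. *The complement of a point in $X$ has no product foliation by CMC spheres.*

The constant $a_0$ can be chosen locally uniformly in $\tau$, so the conjecture fails on an open set of metrics. I do not determine whether all isoperimetric domains are balls when $a\neq0$.

The mechanism behind Theorem B is a resonance. A large sphere is very tall in the fibre direction, and the axes of $g_{\tau,a}$ rotate along the fibres. The anisotropy distorts the sphere near each pole. The poles are far apart but stay at bounded conformal distance, so the interaction of the two distortions does not decay. Its sign oscillates with the height of the sphere. Proposition 4 makes this precise.

We use the following standard facts.

**(F2)** [MMPR1, Theorem 1.4 and §2.1] Isoperimetric domains exist for every volume. They are smooth and compact, with connected boundary of constant mean curvature $\lambda>\mathrm{Ch}(X)$, and $\lambda\to \mathrm{Ch}(X)$ as the volume tends to infinity. The isoperimetric profile $I$ is locally Lipschitz. Isoperimetric domains with volumes tending to $V\in(0,\infty)$ subconverge smoothly, after isometries, to one of volume $V$. For small volume the boundary is a sphere [N].

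## 2. Coordinates and rotational spheres

Let $(r,\varphi)$ be polar coordinates on $\mathbb H^2$, and let $\theta$ be the angle of a unit vector with $\partial_r$. Then
$$\omega:=\omega^1+i\omega^2=e^{-i\theta}(dr+i\sinh r\,d\varphi),\qquad \omega^3=d\theta+\cosh r\,d\varphi .$$
With $\zeta=\theta+\varphi$, the pair $(re^{i\varphi},\zeta)\in\mathbb C\times\mathbb R$ is a global chart. The volume form $2\tau\sinh r\,dr\,d\varphi\,d\zeta$ is independent of $a$. The following maps, which fix $r$, are isometries for every $a$:
$$(\varphi,\zeta)\mapsto(\varphi+t,\zeta+t),\qquad(\varphi,\zeta)\mapsto(\varphi+\pi,\zeta),\qquad(\varphi,\zeta)\mapsto(-\varphi,-\zeta).\tag{1}$$

For $\delta>0$ and $\nu\in[-1,1]$ put
$$b^2=1+4\tau^2,\quad \lambda_0^2=1+\delta^2,\quad \Lambda^2=b^2+\delta^2,\quad D=\delta^2+b^2\nu^2,\quad k=\frac D{2\Lambda},$$
$$\sinh^2\frac R2=\frac{1-\nu^2}{D},\qquad \beta=\arctan\frac{2\tau\nu}{\lambda_0},\qquad Z=\frac{\lambda_0b}{\tau\delta}\arctan\frac{b\nu}\delta .$$
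Let $(\nu,\chi)$ be height and longitude on the round sphere $\mathbb S^2$. The rotational sphere $S_{\lambda_0}\subset X_{\tau,0}$ is the embedding
$$r=R,\qquad\varphi=\chi-\beta,\qquad\zeta=Z-2\beta .\tag{2}$$

To check this, put $n=\sqrt{1-\nu^2}\,e^{i(\chi-Z)}$. Differentiating (2) gives
$$k\Lambda\,\omega=n\Big[-\frac{\lambda_0\nu+2i\tau}{1-\nu^2}\,d\nu+(i\lambda_0-2\tau\nu)\,d\chi\Big],\qquad 2\tau k\Lambda\,\omega^3=\lambda_0\,d\nu+2\tau(1-\nu^2)\,d\chi.\tag{3}$$
Hence the induced metric is $k^{-2}g_{\mathbb S^2}$, and the outward unit normal satisfies $\omega(N)=n$ and $2\tau\omega^3(N)=\nu$. Its radial component is $\lambda_0\tanh(R/2)$. Each hemisphere is a rotational graph over $\mathbb H^2$, so its mean curvature is $(\lambda_0\sinh r\tanh(r/2))'/\sinh r=\lambda_0$.

Since $\nu$ is a Jacobi function, the Jacobi operator of this sphere is
$$L=k^2(\Delta_{\mathbb S^2}+2),\tag{4}$$
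as in [TU].

## 3. Proof of Theorem A

We show that a minimizer of positive genus forces the profile to be so concave that it is too small at infinity. The use of differential inequalities for the profile goes back to [BP]. The test function $v$ below is due to Torralbo and Urbano [TU]. Espinar and Mira [EM] applied it to surfaces of higher genus in $\mathrm{Nil}_3$, using counterparts of (7) and (8) together with the Heisenberg dilations.

**Lemma 1.** *Let $\Sigma\subset X_{\tau,0}$ be a closed connected oriented surface of genus $\gamma$, area $A$ and constant mean curvature $\lambda_0>1$. Let $\nu$ be the vertical component of its unit normal, and put*
$$x=b\nu/\delta,\qquad h=1+x\arctan x,\qquad v=2h/\delta^2 .$$
*Then $Lv\ge1$, with equality on $S_{\lambda_0}$. If $\gamma\ge1$, then*
$$\int_\Sigma vLv\ \ge\ \frac{\delta^2}{2A}\Big(\int_\Sigma v\Big)^2.\tag{5}$$

*Proof.* We use Daniel's structure equations in their sister form [D]. Let $S_0$ be the shape operator, with trace $\lambda_0$, let $J$ be the complex structure, and let $T_0$ be the tangential part of the unit vertical field. Apply to $S_0-\tau J$ and to $T_0$ the constant rotation that takes $\lambda_0/2-\tau J$ to $\Lambda/2$. This gives a symmetric operator $S$ and a vector field $T$ with
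$$\operatorname{tr}S=\Lambda,\quad |T|^2=1-\nu^2,\quad\nabla T=\nu S,\quad\nabla\nu=-ST,\quad K=\det S-b^2\nu^2 .$$
Also $L=\Delta+q$ with $q=|S|^2-b^2(1-\nu^2)$, and $L\nu=0$.

Consider the trace-free operator
$$P=S-\tfrac\Lambda2\,\mathrm{Id}+\tfrac{b^2}\Lambda\big(T\otimes T-\tfrac12|T|^2\,\mathrm{Id}\big).$$
Write its eigenvalues as $\pm k\rho$ with $\rho\ge0$, and put $p=\langle PT,T\rangle$. Then $\nabla\nu=-kT-PT$, and
$$|\nabla\nu|^2=(1-\nu^2)k^2(1+\rho^2)+2kp,\qquad q=2k^2(1+\rho^2)-\tfrac{2b^2}\Lambda p,$$
$$\det S=k^2(1-\rho^2)-\tfrac{b^2}\Lambda\langle\nabla\nu,T\rangle .$$
As a function of $\nu$, $v$ satisfies $v''=4b^2/D^2$ and $v-\nu v'=2/D$. The terms containing $p$ cancel in $Lv$, leaving
$$Lv=v''|\nabla\nu|^2+q(v-\nu v')=1+\rho^2.\tag{6}$$

Let $f$ be smooth and even, and write $\Phi(\nu)=\int_0^\nu f=\Phi(1)\nu+(1-\nu^2)F(\nu)$. The structure equations give
$$fk^2(1-\rho^2)-\tfrac{b^2}\Lambda\operatorname{div}(\Phi T)=f\det S-b^2\nu\Phi=\Phi(1)K-\operatorname{div}\big(F(\nabla\nu+\Lambda T)\big).$$
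Integrate, apply Gauss–Bonnet, and replace $f$ by $f/k^2$. The area element of $S_{\lambda_0}$ is $k^{-2}d\nu\,d\chi$, so
$$\int_\Sigma f(\nu)(1-\rho^2)=(1-\gamma)\int_{S_{\lambda_0}}f(\nu).\tag{7}$$
Taking $f=1$ shows that $\rho=0$ on $S_{\lambda_0}$. Next, integrating $\operatorname{div}(T\arctan x)$ and using $|\langle\nabla\nu,T\rangle|\le k(1+\rho)$ gives
$$\int_\Sigma x\arctan x\le\frac{b^2}{2\Lambda^2}\int_\Sigma(1+\rho)\le\frac12\int_\Sigma(1+\rho).\tag{8}$$

Suppose $\gamma\geq1$. Denote averages over $\Sigma$ by bars, and put $s=(\gamma-1)A(\lambda_0)/A\ge0$. By (7) and $h\ge1$,
$$\overline{\rho^2}=1+s,\qquad \overline{h\rho^2}\ge\bar h+s .$$
By (8), $0\le\bar h-1\le\frac12(1+\sqrt{1+s})\le\sqrt{1+s}$. Therefore
$$\bar h^2\le2\bar h+s\le\overline{h(1+\rho^2)} .$$
By (6), this is (5). ∎

**Lemma 2.** *In $X_{\tau,0}$ we have $I(V)\ge V$ for all $V$, and $I(V)\ge V+cV^{1/3}$ for $V\ge1$, with $c>0$.*

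*Proof.* Let $\Omega$ be a smooth compact domain of volume $V$ and boundary area $A=V+e$. Let $\ell(y)$ be the length of its intersection with the fibre over $y\in\mathbb H^2$, and let $\Pi$ be the area of its projection.

The horizontal lift of the gradient of a Busemann function is a unit field of divergence 1. Hence $e\ge\frac12\int_{\partial\Omega}\nu^2\ge0$, and
$$\Pi\le\int_{\partial\Omega}|\nu|\le\sqrt{2Ae}.$$
Using instead the distance $r$ from any point of $\mathbb H^2$ gives $e\ge\int\ell\,(\coth r-1)$. Using lifts of arbitrary fields of length at most one shows that $\ell$ has total variation at most $A$.

Cover $\mathbb H^2$ by unit discs $B_j$ with bounded overlap. Let $m_j=\int_{B_j}\ell$, let $n_j$ be the $BV(B_j)$ norm of $\ell$, and let $\Pi_j$ be the area of $B_j\cap\{\ell>0\}$. We have shown that $m_j\le Ce$ and $\sum n_j\le CA$. The Sobolev inequality gives $m_j\le C\Pi_j^{1/2}n_j$. By Hölder's inequality,
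$$V\le\sum m_j\le Ce^{1/3}\sum\Pi_j^{1/3}n_j^{2/3}\le Ce^{1/3}\Pi^{1/3}A^{2/3}\le Ce^{1/2}A^{5/6}.$$
If $A\le2V$, this gives $e\ge cV^{1/3}$. Otherwise $e\ge V$. ∎

*Proof of Theorem A.* On the rotational spheres $Lv=1$, so $V'(\lambda)=-\int v<0$. Their areas range over $(0,\infty)$. They therefore define a smooth profile $I_S\ge I$ on $(0,\infty)$, with $I_S'=\lambda$ and
$$I_S''=-\frac1{\int v}>-\frac{I_S'^2-1}{2I_S}.\tag{9}$$
Thus $M_S=I_S(I_S'^2-1)$ is increasing.

By Lemma 2 and (F2), every isoperimetric surface has $\lambda>1$. Deform it with normal speed $v$. Area as a function of enclosed volume is then an upper support function for $I$, with slope $\lambda$ and second derivative $-\int vLv/(\int v)^2<0$. Hence $I$ is concave. Moreover, by (5),
$$I''\le-\frac{I'^2-1}{2I}\tag{10}$$
at every volume where $I$ is twice differentiable and some minimizer has positive genus.

Suppose $(V_1,V_2)$ is a component of $\{I<I_S\}$, where $0\le V_1<V_2\le\infty$. By (F1), all minimizers with these volumes have positive genus. Concavity and (10) show that $M=I(I'^2-1)$ is nonincreasing there.

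Regard $M$ and $M_S$ as functions of the area $A$. The inverse functions of $I$ and $I_S$ have derivatives $(1+M/A)^{-1/2}$ and $(1+M_S/A)^{-1/2}$. The difference $I^{-1}-I_S^{-1}$ is positive on our interval and tends to zero at its left end. So $M<M_S$ at points arbitrarily near that end, and then everywhere on the interval by the two monotonicities. The difference is therefore increasing, which forces $V_2=\infty$.

Now $M$ is bounded at infinity, so $I'-1\le C/V$. This gives $I(V)\le V+C\log V$ for large $V$, contradicting Lemma 2.

Hence $I=I_S$. Comparing (9) with (10) shows that no minimizer has positive genus, and (F1) completes the proof. ∎

## 4. Large spheres in $X_{\tau,a}$

Fix $\tau$. We take $0<\delta\le1$ and $|a|$ small. All constants $C$, and all $O(\cdot)$ bounds, are **uniform in $\delta$**. Put
$$d=\delta^2,\qquad \Theta=\frac{\pi\lambda_0b}{2\tau\delta},\qquad \vartheta=Z-\beta-\chi .$$
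Thus $\vartheta$ is the value of $\theta$ on the sphere (2).

### 4.1. A family of approximate solutions

Fix a smooth even function $\eta(\nu)\in[0,1]$, equal to 1 for $|\nu|\le\frac13$ and to 0 for $|\nu|\ge\frac23$. Let $w(\vartheta,\nu,d,a,u)$ be smooth, $\pi$-periodic in $\vartheta$, and zero when $a=0$. Define $\iota:\mathbb S^2\times(-u_0,u_0)\to X_{\tau,a}$ by
$$r=R+\eta\,(u+w),\qquad\varphi=\chi-\beta,\qquad\zeta=Z-2\beta+(1-\eta)\nu u .\tag{11}$$

Call a function *regular* if it is smooth in the variables $(\nu,\vartheta)\in\mathbb S^2$, $d\in[0,1]$, and $(a,u)$ near $0$. The point is that $d=0$ is included.

For $|\nu|\le\frac34$, the functions $k\vartheta_\nu$, $kR_\nu$, $ke^R$ and $e^{-R}$ are smooth in $(\nu,d)$. So the fields $k\partial_\nu$, $k\partial_\chi$, $\partial_u$ preserve regularity, and $\iota^*\omega$, $\iota^*\omega^3$ take regular values on them. For $\nu>0$,
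$$Z-\Theta=-\frac{\lambda_0b}{\tau\delta}\arctan\frac\delta{b\nu}\quad\text{is smooth in }(\nu,d),\text{ and equals }-\frac1{\tau\nu}\text{ at }d=0.\tag{12}$$
On each polar cap, the constant $\pm\Theta$ is removed by the first isometry in (1).

Consequently the pulled-back metric has regular coefficients in these frames. The mean curvature $\mathcal H$ of the leaves $u=\text{const}$ is regular. The volume form is $k^{-2}W\,d\nu\,d\chi\,du$ with $W$ regular. At $a=u=0$, $W$ equals the normal speed
$$m=\eta\lambda_0\tanh(R/2)+2\tau(1-\eta)\nu^2\ \ge\ 1/C .$$
By compactness, $\iota$ is a local diffeomorphism for $|a|,|u|$ small, uniformly in $\delta$.

**Lemma 3.** *There are smooth functions $\lambda_*(a)$, $c(a)$ with $\lambda_*(0)=c(0)=1$, and a choice of $w$, with the following properties. Put*
$$\lambda=\lambda_*(a)+c(a)(\lambda_0-1).\tag{13}$$
*Then $\mathcal H-\lambda$ and each of its derivatives in $(a,u)$ are $O(D^2)$. The function $w$ is invariant under $(\vartheta,\nu)\mapsto(-\vartheta,-\nu)$. At $a=0$ we have $\partial_a\lambda=0$, and $\partial_aw$ contains only the Fourier modes $e^{\pm2i\vartheta}$.*

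*Proof.* Give $\nu$ weight 1 and $d$ weight 2. It suffices to make the Taylor expansion of $\mathcal H-\lambda$ at $\nu=d=0$ vanish through weight 3, identically in $(\vartheta,a,u)$.

For $|\nu|\le\frac13$, a leaf is a graph $r(\varphi,\theta)$, where $\theta=\vartheta$ and $\nu$ is a function of $\zeta=\theta+\varphi$. Let $\partial=\frac{d\nu}{d\zeta}\partial_\nu$, acting at fixed $\theta$. Then
$$r_\varphi=\partial(R+w),\qquad r_\theta=w_\theta+\partial(R+w).$$
From (2), the following are smooth in $(\nu,d)$, with dots denoting terms of higher weight:
$$\frac{d\nu}{d\zeta}=\tau\Big(\nu^2+\frac d{b^2}\Big)+\cdots,\qquad\partial R=-2\tau\nu+\cdots,\qquad e^{-R}=\frac D4+\cdots.\tag{14}$$
In particular, $\partial$ raises weight by at least one.

The area element of a graph is $2\tau\sinh r\;F\big(\theta,\ r_\theta\coth r-r_\varphi/\sinh r,\ r_\theta\big)\,d\varphi\,d\theta$, where
$$F(\theta,\xi,p)^2=e^{-a}(\cos\theta+\xi\sin\theta)^2+e^a(\xi\cos\theta-\sin\theta)^2+\frac{p^2}{4\tau^2}.$$
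So $\mathcal H$ is a smooth function of $a,\theta,r_\theta,r_{\theta\theta}$ and of
$$e^{-2r},\qquad e^{-r}r_\varphi,\qquad e^{-r}r_{\varphi\theta},\qquad e^{-2r}r_{\varphi\varphi}.$$
These last four quantities have weight at least 3. Put $f(\theta,p)=F(\theta,p,p)$. Modulo terms of weight at least 3,
$$\mathcal H\equiv f-r_\theta f_p-(\partial_\theta+\partial)f_p,\tag{15}$$
where $f$ and $f_p$ are evaluated at $(\theta,r_\theta)$ before differentiating.

We seek
$$w=\sum_{i+2j\le3}w_{ij}(\theta,a,u)\,\nu^id^j,\qquad \mu=\sum_{i+2j\le3}\mu_{ij}(a,u)\,\nu^id^j,$$
with each $w_{ij}$ $\pi$-periodic of mean zero, such that $\mathcal H=\mu$ through weight 3.

Write $w_0=w_{00}$ and $\lambda_*=\mu_{00}$. The equation of weight 0 is
$$e^{w_0}\big(f(\theta,w_0')-\lambda_*\big)=\big(e^{w_0}f_p(\theta,w_0')\big)'.\tag{16}$$
At $a=0$ it has the solution $(w_0,\lambda_*)=(0,1)$, with invertible linearization
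$$(\dot w,\dot\mu)\mapsto-\frac{b^2}{4\tau^2}\dot w''-\dot\mu .$$
The implicit function theorem solves (16) for small $a$. Every further pair $(w_{ij},\mu_{ij})$ satisfies a linear equation. Its operator is the invertible linearization of the weight 0 equation, and its right side is determined by terms of lower weight. So all the pairs exist, are unique, and are smooth in $(a,u)$.

Uniqueness and the third isometry in (1) give the symmetry of $w$, and show that $\mu$ is even in $\nu$. At $a=0$ the equations have no explicit dependence on $\theta$, so $w=0$. Their first derivative in $a$ has a source containing only the modes $e^{\pm2i\theta}$. So the same is true of $\partial_aw$, and $\partial_a\mu=0$ at $a=0$.

It remains to compute the weight 2 part $\mu_2$ of $\mu$. Put
$$y=r_\theta-w_0',\qquad J=e^{w_0}\big(f_p(\theta,w_0'+y)-f_p(\theta,w_0')\big).$$
By (15) and (16), modulo terms of weight at least 3,
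$$e^{w_0}(\mathcal H-\lambda_*)\equiv-(\partial_\theta+\partial)J-\tfrac12yJ .$$
Since $\mu$ has no term of weight 1, the weight 1 part $J_1=e^{w_0}f_{pp}\,y_1$ is independent of $\theta$. By (14), $y_1$ has mean $-2\tau\nu$. Hence $J_1=-2\tau\alpha\nu$, where $\alpha(a)$ is the harmonic mean of $e^{w_0}f_{pp}(\theta,w_0')$. Averaging the terms of weight 2 over $\theta$ gives
$$\overline{e^{w_0}}\,\mu_2=2\tau^2\alpha\Big(\nu^2+\frac d{b^2}\Big)-2\tau^2\alpha\nu^2=\frac{2\tau^2\alpha}{b^2}\,d .$$
Thus $\mu=\lambda_*(a)+c(a)d/2$, with $c(0)=1$. This agrees with (13) through weight 3. ∎

### 4.2. The energy of the exact spheres

For the spheres of $X_{\tau,a}$, put $E(\lambda)=A(\lambda)-\lambda V(\lambda)$. Then $E'=-V$.

**Proposition 4.** *For $|a|$ small, $\lambda_*(a)=\mathrm{Ch}(X_{\tau,a})$. With $\lambda$ given by (13), there are constants $c_1(a),c_2(a)$ such that*
$$E(\lambda)=\frac{c_1(a)}\delta+c_2(a)-\frac{\pi a^2}{12}\operatorname{Re}\big(B^2e^{-4i\Theta}\big)+\mathcal R,\qquad\limsup_{\delta\to0}|\mathcal R|\le C|a|^3,\tag{17}$$
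*where*
$$B=-\frac{3\tau^2}{2b^2}(1+2i\tau)\,e^{2i/\tau}\ne0 .$$

*Proof.* Gradients, integrals and Sobolev norms refer to the round sphere unless stated otherwise.

**Step 1: the functional.** For a small function $u$ on $\mathbb S^2$, let $\mathcal E(u)$ be area minus $\lambda$ times algebraic volume for the surface $x\mapsto\iota(x,u(x))$. Apply the divergence theorem to the unit normal $\mathcal N$ of the leaves. This gives
$$\mathcal E(u)=\mathcal E(0)+\int_{\mathbb S^2}\big[U(x,u)+k^{-2}G(x,u,k\nabla u)\big],\qquad U=\int_0^uk^{-2}W(\mathcal H-\lambda)\,du .$$
The $G$ term is the integral of $1-\langle\mathcal N,N\rangle$ over the graph. The function $G(x,u,P)$ is regular in $(x,d,a,u)$, smooth in $P$, and vanishes to second order at $P=0$. Moreover,
$$G_{PP}=m^2\,\mathrm{Id}+O(|a|+|u|+|P|).$$

By Lemma 3, all derivatives of $U$ in $(a,u)$ are uniformly bounded. At $a=u=0$ we have $\mathcal H=\lambda$ and $\partial_u\mathcal H=-Lm$. So (4) gives
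$$U_u(x,0)=a\,m\sigma+O(a^2),\qquad U_{uu}=-m(\Delta+2)m+O(|a|+|u|),$$
where
$$\sigma:=k^{-2}\,\partial_a\mathcal H\big|_{a=u=0}=O(1).$$

**Step 2: the exact solution.** We work with functions invariant under $\chi\mapsto\chi+\pi$ and $(\nu,\chi)\mapsto(-\nu,-\chi)$. By (1) and Lemma 3, $\mathcal E$ has these symmetries. No nonzero first spherical harmonic has them. Hence
$$\mathcal Lu=-m(\Delta+2)(mu)$$
is an isomorphism $W^{1,4}\to W^{-1,4}$ on invariant elements, with uniformly bounded inverse.

To control the gradient nonlinearity, temporarily replace $G$ by
$$\hat G=\tfrac12m^2|P|^2+\eta(|P|/\varepsilon)\big(G-\tfrac12m^2|P|^2\big).$$
With $C$ independent of the small number $\varepsilon$,
$$|\hat G_{PP}-m^2\mathrm{Id}|\le C\big(|a|+|u|+\min(|P|,\varepsilon)\big),\qquad|\hat G_{uP}|\le C|P|,\qquad|\hat G_u|+|\hat G_{uu}|\le C|P|^2 .$$
The Euler–Lagrange equation has the form $\mathcal Lu=-U_u(\cdot,0)+\mathcal Q(u)$, with $\mathcal Q(0)=0$. In the displayed bounds the powers of $k$ cancel when $P=k\nabla u$. Since $W^{1,4}\subset L^\infty$ and $L^2\subset W^{-1,4}$, we obtain
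$$\|\mathcal Q(u)-\mathcal Q(\tilde u)\|_{W^{-1,4}}\le C\big(|a|+\varepsilon+\|u\|_{W^{1,4}}+\|\tilde u\|_{W^{1,4}}\big)\|u-\tilde u\|_{W^{1,4}} .$$
Fix $\varepsilon$ small. For small $|a|$, the contraction principle gives a solution with $\|u\|_{W^{1,4}}\le C|a|$.

We now remove the truncation. In the metric $k^{-2}g_{\mathbb S^2}$ the equation reads
$$-\operatorname{div}\hat G_P+\hat G_u+W(\mathcal H-\lambda)=0 .$$
Work in exponential charts of fixed radius for this metric. By §4.1, this is a uniformly elliptic scalar equation with quadratic gradient growth, and its coefficients have uniformly bounded derivatives. The interior $C^{1,\alpha}$ estimate for bounded weak solutions [LU, Chapter 4] and Schauder theory bound $u$ uniformly in $C^{2,\alpha}$.

Subtract the value of the left side at the zero function. This exhibits $u$ as a solution of a linear elliptic equation with uniformly Hölder coefficients and right side $O(a)$ in $C^\alpha$. Since $\|u\|_\infty\le C|a|$, Schauder's estimate gives
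$$|k\nabla u|\le C|a|.$$

For small $|a|$ the truncation is therefore inactive, and the graph is a smooth immersed sphere of mean curvature $\lambda$. By (F1) it is $S_\lambda$. Its area is comparable to $\int k^{-2}$, which tends to infinity as $\delta\to0$. Since $A(\lambda)$ is continuous on $(\mathrm{Ch},\infty)$, it follows that $\lambda_*(a)=\mathrm{Ch}(X_{\tau,a})$.

The gradient bound also gives $\mathcal Q(u)=O(a^2)$. Hence $u=-a\mathcal L^{-1}(m\sigma)+O(a^2)$ in $W^{1,4}$, and
$$E(\lambda)=\mathcal E(0)-\frac{a^2}2\big\langle\sigma,(-\Delta-2)^{-1}\sigma\big\rangle+O(|a|^3).\tag{18}$$

**Step 3: $\mathcal E(0)$ does not oscillate.** Compute the volume as the surface integral of $2\tau(\cosh r-1)\,d\varphi\wedge d\zeta$. The density of $\mathcal E(0)$ is then $D^{-2}$ times a regular function. Integration in $\chi$ averages out $\vartheta$, so
$$\mathcal E(0)=\int_{-1}^1\frac{\mathfrak e(\nu,d,a)}{D^2}\,d\nu ,$$
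where $\mathfrak e$ is continuous, even in $\nu$, and smooth near $\nu=d=0$.

The value $\mathfrak e(0,0,a)$ is a multiple of the mean of $e^{w_0}(f-\lambda_*)$, which is zero by (16). Thus $\mathfrak e=\mathfrak e_1(a)\nu^2+\mathfrak e_2(a)d+O(D^2)$. Integrate the first two terms explicitly and apply dominated convergence to the remainder. For fixed $a$ this gives
$$\mathcal E(0)=c_1(a)/\delta+\text{const}+o(1)\qquad(\delta\to0).\tag{19}$$

**Step 4: the source $\sigma$.** We first compute the derivative $\dot H$ at $a=0$ of the $g_{\tau,a}$-mean curvature of the fixed surface (2). Let $E_i$ be the left invariant orthonormal frame of $g_{\tau,0}$. These fields are divergence free, and the volume form does not depend on $a$. The derivative of the unit normal is
$$-N_1E_1+N_2E_2+\tfrac12\operatorname{Re}(n^2)N .$$
Take its divergence, and use (3) and $Z'=\lambda_0b^2/(\tau D)$. With $\nabla^S$ the gradient on the surface,
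$$\omega(\nabla^Sn)=\frac k\Lambda n^2\big[-\lambda_0+iZ'(\lambda_0\nu+2i\tau)\big],$$
$$\dot H=\operatorname{Re}\Big[\frac{\lambda_0}2n^2-\omega(\nabla^Sn)\Big]=\frac{\lambda_0}{2\Lambda^2}\operatorname{Re}\Big[n^2\Big(\Lambda^2+D+2b^2-\frac{i\lambda_0b^2\nu}\tau\Big)\Big].$$

Including the motion of the surface (11) gives
$$\sigma=k^{-2}\dot H-(\Delta+2)\big(\eta\lambda_0\tanh(R/2)\,\partial_aw\big).$$
By Lemma 3, $\sigma=\operatorname{Re}(\sigma_\delta(\nu)e^{2i\chi})$, where $|\sigma_\delta|\le C$ and $\sigma_\delta(-\nu)=\overline{\sigma_\delta(\nu)}$. On this Fourier mode, $\Delta+2$ acts as
$$\mathcal Jy=\big((1-\nu^2)y'\big)'-\frac{4y}{1-\nu^2}+2y .$$
By (12), as $\delta\to0$ the functions $e^{2i\Theta}\sigma_\delta$ converge pointwise and boundedly on $(0,1)$ to
$$\sigma_*=\frac{2(1-\nu^2)}{b^2\nu^4}\Big(3+\nu^2-\frac{i\nu}\tau\Big)e^{2i/(\tau\nu)}-\mathcal J\big(z(\nu)e^{2i/(\tau\nu)}\big).\tag{20}$$
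Here $z$ is smooth on $[0,1]$ and vanishes near $1$.

**Step 5: the interaction of the two hemispheres.** The function
$$j(\nu)=\frac{(2+\nu)(1-\nu)}{1+\nu}$$
solves $\mathcal Jj=0$. The Green function of $-\mathcal J$ is the bounded symmetric kernel equal to $j(\nu)j(-\nu')/12$ for $\nu\ge\nu'$.

Split the double integral for the quadratic term in (18) according to the signs of $\nu$ and $\nu'$. When the signs agree, the phases $e^{\pm2i\Theta}$ cancel. When they differ, the kernel factors. Dominated convergence gives
$$\big\langle\sigma,(-\Delta-2)^{-1}\sigma\big\rangle=\text{const}+\frac\pi6\operatorname{Re}\big(B^2e^{-4i\Theta}\big)+o(1),\qquad B=\int_0^1\sigma_*j\,d\nu .\tag{21}$$

To compute $B$, integrate first over $[\epsilon,1]$. By Green's identity, the $\mathcal J$ term of (20) contributes only a boundary term at $\epsilon$. In the other term substitute $t=1/\nu$, and put $Y=2t-3+t^{-2}$. Its integrand becomes $2/b^2$ times
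$$Y\Big(3t+\frac1t-\frac i\tau\Big)e^{2it/\tau}=(6t^2-9t+3)\,e^{2it/\tau}-\frac12\big(Ye^{2it/\tau}\big)' .$$
This has an elementary primitive, whose value at $t=1$ is $\frac{3\tau^2}4(1+2i\tau)e^{2i/\tau}$. Therefore
$$\int_\epsilon^1\sigma_*j\,d\nu=-\frac{3\tau^2}{2b^2}(1+2i\tau)e^{2i/\tau}+\epsilon^{-2}z_1(\epsilon)\,e^{2i/(\tau\epsilon)},$$
with $z_1$ smooth at $0$.

The left side converges as $\epsilon\to0$, because $\sigma_*$ is bounded. This forces $z_1(0)=z_1'(0)=z_1''(0)=0$, so the last term tends to zero and $B$ has the stated value. Combining (18), (19) and (21) proves (17). ∎

## 5. Proof of Theorem B

**Part 1.** Fix $a\ne0$ so small that $C|a|<\pi|B|^2/12$, with $C$ as in (17).

The function $\Theta$ increases to infinity as $\delta$ decreases to $0$. So there are triples $\lambda^-<\lambda^\circ<\lambda^+$, arbitrarily close to $\mathrm{Ch}(X)$, whose values of $\Theta$ are spaced by $\pi/4$ and at which $\operatorname{Re}(B^2e^{-4i\Theta})$ equals $|B|^2$, $-|B|^2$, $|B|^2$ respectively. Write $\lambda^\circ=t\lambda^-+(1-t)\lambda^+$.

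We have $\lambda^+-\lambda^-=O(\delta^3)$ and $\frac{d^2}{d\lambda^2}\delta^{-1}=O(\delta^{-5})$. So on $[\lambda^-,\lambda^+]$ the term $c_1(a)/\delta$ is within $O(\delta)$ of an affine function of $\lambda$. By (17),
$$E(\lambda^\circ)-tE(\lambda^-)-(1-t)E(\lambda^+)\ \ge\ \frac\pi6|B|^2a^2-2C|a|^3-o(1)>0$$
for triples close enough to $\mathrm{Ch}(X)$. Hence $E$ is not convex on $[\lambda^-,\lambda^+]$, and $V'=-E''$ is positive somewhere in that interval. This gives the sequence $\lambda_n$.

Let $\psi$ be the outward normal speed of the family $S_\lambda$ at $\lambda_n$. Then $L\psi=-1$ and $\int\psi=V'(\lambda_n)>0$. Let $\phi$ be a first eigenfunction of $L$. The index form $Q(f)=-\int fLf$ satisfies $Q(\phi)<0$, by (F1). The function
$$f=\phi-\frac{\int\phi}{V'(\lambda_n)}\,\psi$$
has mean zero, and
$$Q(f)=Q(\phi)-\frac{(\int\phi)^2}{V'(\lambda_n)}<0 .$$
So $S_{\lambda_n}$ is unstable under volume-preserving variations.

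**Part 2.** Suppose that for every $V\ge V_0$ the isoperimetric domain is unique and is bounded by a sphere. By (F2), its mean curvature is a continuous function of $V$, is greater than $\mathrm{Ch}(X)$, and tends to $\mathrm{Ch}(X)$. It therefore takes one of the values $\lambda_n$. By (F1), $S_{\lambda_n}$ is then isoperimetric, contradicting Part 1. So the conjecture fails for an unbounded set of volumes.

Now suppose only that the isoperimetric domain is unique for every volume. By the smooth compactness in (F2), the genus of its boundary is locally constant in $V$. It is zero for small $V$, hence for all $V$. We have just excluded this. So uniqueness fails for some volume.

**Part 3.** Suppose there is such a foliation, and let $\lambda(t)$ be the mean curvature of its leaves, ordered outwards. The enclosed volume $V(\lambda(t))$ increases strictly from $0$ to $\infty$. Thus $\lambda(t)$ is continuous and injective. Since $V$ is continuous and positive on $(\mathrm{Ch}(X),\infty)$, the range of $\lambda(t)$ is this whole interval. Hence $V$ is monotone on it.

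By Part 1, $V$ must be increasing, and then so is $A$, because $A'=\lambda V'$. But $A(\lambda)\to\infty$ as $\lambda\searrow\mathrm{Ch}(X)$, a contradiction. ∎
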